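\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Cr}{C^{*}_{r}(G;\R)}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\actson}{\curvearrowright}

\begin{document}
\title{Stable Bernoullicity of Algebraic Actions Defined by Invertible Convolution Operators}
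\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countably infinite group and let $f\in M_n(\Z(G))$ be invertible as a convolution operator on $\ell^2(G)^{\oplus n}$. Hayes showed that the associated algebraic action $G\actson X_f$ is weakly contained in a Bernoulli shift. We prove an isomorphism theorem: if $G$ satisfies the Baum--Connes conjecture, then the product of $X_f$ with some finite entropy Bernoulli shift is isomorphic to a finite entropy Bernoulli shift. In particular, $X_{Nf}$ is Bernoulli for every large integer $N$. This covers every expansive principal action of a free, hyperbolic or a-T-menable group, as well as many nonexpansive ones. For arbitrary $G$ we show that the only possible obstruction is the class of $f$ in real $K$-theory modulo the image of the assembly map. It follows that $X_f$ is always a direct factor of a finite entropy Bernoulli shift.
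\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a countably infinite, discrete group and set $V=G\times\{1,\dots,n\}$. We identify $f\in M_n(\R(G))$ with the $G$-invariant $V\times V$ matrix whose entry at $((g,k),(h,l))$ is the coefficient of $g^{-1}h$ in $f_{kl}$. As an operator on $\ell^2(V)$ this matrix is unitarily equivalent to the convolution operator $\lambda(f)$, and we write $\|f\|$ for its norm. When $f\in M_n(\Z(G))$, the Pontryagin dual of $\Z(G)^{\oplus n}/\Z(G)^{\oplus n}f$ is
\[X_f=\{x\in\T^V: fx=0\},\qquad \T=\R/\Z.\]
We equip $X_f$ with its Haar measure and the shift action of $G$. This paper is about the problem of deciding when $G\actson X_f$ is isomorphic to a Bernoulli shift.

For $G=\Z^d$ the problem was solved by Rudolph and Schmidt \cite{RS}. For general $G$, Hayes \cite{HayesWE} proved that $X_f$ is weakly contained in a Bernoulli shift if $\lambda(f)$ is invertible, or just has an $\ell^2$ formal inverse. He was motivated by the question of whether $X_f$ is Bernoulli when $f$ is invertible in $\ell^1$, that is, when the action is expansive (see also \cite{LiLiu}). For nonamenable groups, approximation does not lead to isomorphism: even a factor of a Bernoulli shift can fail to be Bernoulli \cite{Popa}. Lind and Schmidt \cite{LS} found an isomorphism for $f=3-a-b$ over the free group. Following further work of Hayes \cite{HayesHM}, Li and Liu \cite{LiLiu} extended this to all positively lopsided $f$. This means that one coefficient exceeds the sum of all the others in absolute value, and sits at the bottom of the support for some invariant partial order on $G$.

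We show that the question has a positive answer after stabilization, for a large class of groups and with no hypothesis on $f$ beyond invertibility on $\ell^2$. Call two actions $X,Y$ \emph{stably isomorphic} if $X\times\bB\cong Y\times\bB'$ for some Bernoulli shifts $\bB,\bB'$ of \emph{finite} base entropy. Call $X$ \emph{stably Bernoulli} if it is stably isomorphic to a point. Stabilization does not take us out of the class of actions under study. Indeed, multiplication by $N$ maps $X_{Nf}$ onto $X_f$ and has a coordinatewise Borel section, so
\begin{equation}\label{E:scale}
X_{Nf}\cong X_f\times(\Z/N\Z)^V.
\end{equation}

\begin{thm}\label{T:main}
Let $G$ be a countably infinite group which satisfies the Baum--Connes conjecture, and let $f\in M_n(\Z(G))$ be such that $\lambda(f)$ is invertible. Then $G\actson X_f$ is stably Bernoulli. Moreover, $G\actson X_{Nf}$ is isomorphic to a Bernoulli shift for all sufficiently large integers $N$.
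\end{thm}

The hypothesis on $G$ holds for all a-T-menable groups \cite{HK} and all subgroups of hyperbolic groups \cite{Laf,MY}. So the theorem applies to free groups, surface groups, and many groups with property (T). If $G$ is sofic, then by \cite{HayesFK} the base entropy of the Bernoulli shift is the logarithm of the Fuglede--Kadison determinant of $Nf$.

Counterexamples to the Baum--Connes conjecture have recently been announced \cite{OAI}, so we record what the proof gives for an arbitrary group. Let $\Cr$ be the real reduced group $C^*$-algebra. If $\lambda(f)$ is invertible, then $f$ has a class $[f]$ in $KO_1(\Cr)=\pi_0(GL_\infty(\Cr))$.

\begin{thm}\label{T:K}
Let $G$ be any countably infinite group, and let $f\in M_n(\Z(G))$ be such that $\lambda(f)$ is invertible. The stable isomorphism class of $G\actson X_f$ depends only on $[f]$. If $[f]$ lies in the image of the assembly map $KO_1^G(\underline{E}G)\to KO_1(\Cr)$, then $X_f$ is stably Bernoulli, and $X_{Nf}$ is Bernoulli for all large $N$.
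\end{thm}

\begin{cor}\label{C:all}
Let $G$ and $f$ be as in Theorem \ref{T:K}, with no assumption on $[f]$.
\begin{enumerate}[(i)]
\item If the spectrum of $\lambda(f)$ misses $(-\infty,0]$, then $X_f$ is stably Bernoulli.
\item The action $X_f\times X_{f^*}$ is stably Bernoulli. In particular, $X_f$ is a direct factor of a Bernoulli shift of finite base entropy.
\end{enumerate}
\end{cor}

For example, (i) applies to $f=b-\sum_x a_xx$ whenever $\|\sum_x a_x\lambda(x)\|<b$, which includes the harmonic models considered in \cite{HayesWE}. On the free group with basis $a_1,\dots,a_r$ it applies to $f=m-a_1-\dots-a_r$ as soon as $m>2\sqrt{r-1}$, by \cite{AO}. If also $m\le r$, then some unitary character of $G$ kills $f$, so the action is not expansive. For $m$ large and $r\le m^{3/2}$, Proposition \ref{P:scalar} and \eqref{E:scale} show that $X_{2f}$ is already Bernoulli.

We do not show that one can take $N=1$ in Theorem \ref{T:main}, so the unstabilized question remains open. We also do not prove an isomorphism theorem for those $f$ which only have an $\ell^2$ formal inverse.

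The main difficulty is that $f^{-1}$ is only square summable. Changing a fraction $p$ of the input of a coding map can then change a fraction of about $\sqrt p$ of its output, and this defeats percolation arguments for injectivity. We use a renormalization instead. When $f$ is close to a large scalar, we decompose $X_f$ exactly into independent digits, a sparse determinantal set $S$, and an algebraic system living on $S$. Since $S$ is sparse, it costs very little entropy to make the matrix of the new system much closer to a scalar, and we repeat. The gain is fast enough to beat the square roots, and this leads to homotopy invariance. Classes in the image of the assembly map contain summable orthogonal matrices, and for those we use the rotation invariance of the Gaussian density.

Several ingredients have known ancestors. The decomposition is an infinite-dimensional relative of the periodic tilings by mixed parallelepipeds in \cite{McD,DM}. The use of relative Ornstein theory along an element of the full group follows Bowen \cite{BowenOrn} and Seward \cite{Seward}. The triangular factorization in Lemma \ref{L:precondition} is Atkinson's \cite{Atk}, and the comparison argument in Proposition \ref{P:orthogonal} is Dobrushin's \cite{Dob}.

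\section{Preliminaries on equivariant random fields}\label{S:prelim}

All random objects below are defined on a standard probability space with a measure-preserving action of $G$, and are $G$-equivariant. We enlarge this space by independent i.i.d.\ families whenever convenient. A \emph{field} is a random function on $V$, or on a random subset of $V$; in the second case we extend it by zero. The letter $\cE$ denotes an invariant $\sigma$-algebra, and $\cE[\xi]$ is the $\sigma$-algebra generated by $\cE$ and $\xi$. We let $o=(e,k)$ with $k$ uniform and independent of everything else. The mass transport principle says that $\E\sum_v m(o,v)=\E\sum_v m(v,o)$ for equivariant $m\ge0$.

For $t\in\T$, let $|t|$ be its distance to $0$. Let $\{t\}\in[-1/2,1/2)$ and $\ell(t)\in[0,1)$ be its representatives. For a real or $\T$-valued field set $\|\xi\|_p=(\E|\xi_o|^p)^{1/p}$.

Let $A\subseteq V$ be an $\cE$-measurable random set. A \emph{kernel} on $A$ is an $\cE$-measurable real $A\times A$ matrix for which the entries, and the number of nonzero entries in each row and column, are bounded by a constant. Its norm $\|T\|$ is the essential supremum of its operator norm on $\ell^2(A)$. The norm closure $\cA$ of the kernels is a real $C^*$-algebra, so it contains the inverse of any of its elements with essentially bounded inverse.

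We need two elementary estimates. If $T$ is an integer kernel, then its rows and columns have $\ell^1$-norm at most $\|T\|^2$. By Cauchy--Schwarz and mass transport,
\begin{equation}\label{E:schur}
\|Ta\|_2\le\|T\|^2\|a\|_2\quad\text{for every $\T$-valued field $a$.}
\end{equation}
Next, let $a,\bar a$ be $\T$-valued fields on $A$, and suppose that each $a_v$ is uniform given $A$. Then
\begin{equation}\label{E:cut}
\|\{a\}-\{\bar a\}\|_2\le2\|a-\bar a\|_2^{1/3},\qquad\|\ell(a)-\ell(\bar a)\|_2\le2\|a-\bar a\|_2^{1/3}.
\end{equation}
To see this, put $\delta=\|a-\bar a\|_2$. The representatives differ by $|a_o-\bar a_o|$ unless this distance is at least $\delta^{2/3}$ or $a_o$ is within $\delta^{2/3}$ of the discontinuity. These events have total probability at most $3\delta^{2/3}$.

A kernel need not satisfy $\|T\xi\|_2\le\|T\|\|\xi\|_2$ when $G$ is nonamenable, as constant fields show. Call a real field $\xi$ on $A$ \emph{tempered} over $\cE$ if there is a $C$ with $\|T\xi\|_2\le C\|T\|$ for all kernels $T$. Tempered fields form a vector space. A bounded field whose coordinates are orthogonal given $\cE$ is tempered.

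\begin{lem}\label{L:tempered}
If $\xi$ is tempered, then $\|T\xi\|_2\le\|T\|\|\xi\|_2$ for every kernel $T$. Hence $\cA$ acts on tempered fields, with the same bound.
\end{lem}

\begin{proof}
By mass transport, $T^*T$ is a bounded positive operator on the Hilbert space of square integrable fields. Since $\|(T^*T)^k\xi\|_2\le C\|T\|^{2k}$ for all $k$, the spectral measure of $\xi$ is supported in $[0,\|T\|^2]$.
\end{proof}

In particular, the bound holds for the difference of two tempered fields under any invariant coupling over $\cE$. If $\xi$ is bounded with conditionally orthogonal coordinates and $T\in\cA$, then $(T\xi)_v$ is the $L^2$-convergent series $\sum_uT_{vu}\xi_u$.

\begin{lem}\label{L:section}
Let $F$ be an integer kernel on $A$ which is invertible in $\cA$, and let $X_F=\{x\in\T^A:Fx=0\}$. Suppose that, given $\cE$, the fields $x\in X_F$ and $\theta\in\T^A$ are independent and Haar distributed. Set
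\[\iota_F(\theta)=F^{-1}\{\theta\}\bmod1,\qquad w=x+\iota_F(\theta).\]
Then $w$ is Haar distributed on $\T^A$ given $\cE$, and $\theta=Fw$, $x=w-\iota_F(Fw)$.
\end{lem}

\begin{proof}
The field $\{\theta\}$ is tempered, so $\iota_F(\theta)$ is defined and $F\iota_F(\theta)=\theta$. The homomorphism $F\colon\T^A\to\T^A$ is onto because its dual is injective. Haar measure is therefore the average of the Haar measures on its fibers.
\end{proof}

Thus $X_f\times\T^V\cong\T^V$ when $\lambda(f)$ is invertible. So $X_f$ is a factor of a Bernoulli shift, and in particular is mixing. Our task is to replace $\T^V$ by shifts of finite entropy.

A \emph{tower} over $\cE$ is a family $(\xi^\alpha)$ of integer-valued fields, indexed by a countable well-ordered set, such that the coordinates of each $\xi^\alpha$ are conditionally independent given $\cE[\xi^\beta:\beta<\alpha]$. Its \emph{cost} is
\[\sum_\alpha\frac1n\sum_{k=1}^nH\big(\xi^\alpha_{(e,k)}\,\big|\,\cE[\xi^\beta:\beta<\alpha]\big).\]

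\begin{lem}\label{L:tower}
Suppose that the factor $Y$ corresponding to $\cE$ is free and ergodic, and let $\cT$ be a tower over $\cE$ of cost $c<\infty$. Then the factor corresponding to $\cE[\cT]$ is isomorphic over $Y$ to $Y\times\bB$, where $\bB$ is a Bernoulli shift of base entropy $nc$.
\end{lem}

\begin{proof}
We use Thouvenot's relative isomorphism theorem \cite{Th} (see also \cite{Austin}) in the following form. Suppose that a $\Z$-system is generated over an ergodic factor by a finite-valued process whose terms are conditionally independent over that factor. Then the extension is relatively very weak Bernoulli, so it is generated by an i.i.d.\ process which is independent of the factor and has the same relative entropy.

We may replace each $\xi^\alpha$ by the sequence of indicator fields of its values, without changing the cost. A countable product of Bernoulli shifts is Bernoulli, and its product with $Y$ is free and ergodic. So by transfinite induction it suffices to treat one finite-valued field $\xi$. Write $\xi_g=(\xi_{(g,k)})_k$.

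Choose an ergodic transformation $y\mapsto\gamma(y)y$ in the full group of $G\actson Y$ \cite[Theorem 3.5]{Kechris}, and lift it to the extension by $Uz=\gamma(y(z))z$. By freeness and aperiodicity, the variables $\xi_e\circ U^j$ are the values of $\xi$ at distinct, $\cE$-measurable elements of $G$. So they are conditionally independent. Let $(\eta\circ U^j)_j$ be the i.i.d.\ process given by Thouvenot's theorem, and put $\eta_g(z)=\eta(g^{-1}z)$.

Given $y$, the $U$-orbits partition $G$ into lines. On each line $\xi$ and $\eta$ determine each other, and $\eta$ is i.i.d.\ with a fixed marginal. Distinct lines are independent. Hence $(\eta_g)_{g\in G}$ is i.i.d., is independent of $\cE$, and generates $\cE[\xi]$ over $\cE$.
\end{proof}

Our constructions will use auxiliary randomness of infinite entropy. This is harmless if the isomorphism leaves that randomness unchanged.

\begin{lem}\label{L:omega}
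Let $G$ be nonamenable and let $\Omega$ be a Bernoulli shift. If $\Omega\times X$ and $\Omega\times Y$ are isomorphic over $\Omega$, then $\bB\times X\cong\bB\times Y$ for every nontrivial Bernoulli shift $\bB$.
\end{lem}

\begin{proof}
All nontrivial Bernoulli shifts over a nonamenable group factor onto each other \cite{BowenFRI}. Pull the isomorphism back along a factor map $\bB\to\Omega$.
\end{proof}

We finish this section with a way to produce towers. Let $W$ be the $1$-Wasserstein distance between probability measures on $\Z$. Call an integrable, integer-valued field $s$ \emph{weakly dependent} over $\cE$ if there is a measurable equivariant rule, allowed to depend on $\cE$, which assigns to $K\subseteq V$, $t\in\Z^K$ and $v\notin K$ a probability measure $\pi_v(K,t)$ on $\Z$, so that:
\begin{enumerate}[(a)]
\item for each fixed $K$, the conditional law of $s_v$ given $\cE$ and $s|_K$ is $\pi_v(K,s|_K)$;
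\item for every random set $K$ and integrable integer fields $t,t'$ on $K$,
\[\E\big[1_{o\notin K}\,W(\pi_o(K,t),\pi_o(K,t'))\big]\le\tfrac12\|t-t'\|_1.\]
\end{enumerate}

\begin{lem}\label{L:picard}
Let $s$ be weakly dependent over $\cE$. Let $\tau,\upsilon$ be i.i.d.\ uniform $[0,1]$-valued fields, independent of each other and of $\cE[s]$. There is an $\cE[s,\tau,\upsilon]$-measurable family $\cT$ such that:
\begin{enumerate}[(i)]
\item $\cT$ is a tower over $\cE[\tau]$, and $s$ is $\cE[\tau,\cT]$-measurable;
\item $\cT$ is a tower over every invariant $\cG\supseteq\cE[s,\tau]$ which is independent of $\upsilon$.
\end{enumerate}
In both cases the cost is at most $C\|s\|_1^{1/2}$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $K_r=\{u:\tau_u<r\}$, and for a field $t$ write $\pi_v(t)=\pi_v(K_{\tau_v},t|_{K_{\tau_v}})$. Set
\[U_v=\pi_v(s)\big((-\infty,s_v)\big)+\upsilon_v\,\pi_v(s)(\{s_v\}).\]
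By (a), $U_v$ is uniform given $\cE[\tau]$ and the pairs $(s_u,\upsilon_u)$ with $\tau_u<\tau_v$. So the $U_v$ are independent given $\cE[\tau]$. They are also independent given $\cG$. Let $\Psi(t)_v$ be the $U_v$-quantile of $\pi_v(t)$, so that $\Psi(s)=s$.

For $i\ge0$ let $I_i=[1-2^{-i},1-2^{-i-1})$ and $V_i=\{v:\tau_v\in I_i\}$. Let $t^{i,0}$ equal $s$ on $V_0\cup\dots\cup V_{i-1}$ and $0$ elsewhere. Obtain $t^{i,j+1}$ from $t^{i,j}$ by replacing its values on $V_i$ with those of $\Psi(t^{i,j})$. Put $\delta_{i,j}=\|(t^{i,j}-s)1_{V_i}\|_1$.

By induction, $t^{i,j}|_{K_r}$ is determined by $\cE$, $K_r$ and the restriction of $(\tau,s,\upsilon)$ to $K_r$. Since the quantile coupling attains $W$,
\[\delta_{i,j+1}=\int_{I_i}\E\big[W\big(\pi_o(K_r,t^{i,j}|_{K_r}),\pi_o(K_r,s|_{K_r})\big)\,\big|\,\tau_o=r\big]\,dr.\]
The data just listed have the same law given $\tau_o=r$ as given $\tau_o\ge r$. So (b) yields
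\[\delta_{i,j+1}\le\frac{\delta_{i,j}}2\int_{I_i}\frac{dr}{1-r}\le\frac{\delta_{i,j}}2,\]
and hence $\delta_{i,j}\le2^{-i-j}\|s\|_1$.

Let $\cT$ consist of the fields $t^{i,j+1}-t^{i,j}$, ordered lexicographically. Those with first index $i$ sum to $s1_{V_i}$. Thus the $v$-coordinate of each member of $\cT$ is a function of $U_v$, of $\cE[\tau]$, and of the earlier members. Conditioning an independent family on one function of each of its variables preserves independence, and by martingale convergence this persists at limit stages. This proves (i) and (ii). The bound on the cost follows from the inequality $H(Z)\le C'(\E|Z|)^{1/2}$, valid for all integer-valued random variables $Z$.
\end{proof}

\section{Matrices close to a scalar}\label{S:scalar}

In this section we treat matrices which are close to a large scalar in operator norm. The first lemma is the decomposition described in the introduction. It is a measure-theoretic form of the expansion of $\det((N-M)+(M+E))$ in the principal minors of $M+E$.

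\begin{lem}\label{L:split}
Let $M,N$ be positive integers of the same parity with $\sigma=M/N\le1/2$. Let $E$ be an integer kernel on $A$ with $\|E\|\le M/8$, and put $F=N+E$. Let $w$ be Haar distributed on $\T^A$ given $\cE$, and put $\theta=Fw$. There are a random set $S\subseteq A$, an integer field $d$ on $A\setminus S$, and a field $x\in\T^S$, all $\cE[w]$-measurable, with the following properties. Write $B=M+E|_{S\times S}$.
\begin{enumerate}[(i)]
\item We have $\PP(o\in S)\le2\sigma$, and $1_S$ is weakly dependent over $\cE$.
\item Given $\cE[S]$, the fields $\theta,d,x$ are independent, $\theta$ is Haar distributed on $\T^A$, $x$ is Haar distributed on $X_B$, and $d$ is i.i.d.\ uniform on a set of size $N-M$.
\item For any invariant coupling of two copies $(w,x),(\bar w,\bar x)$ over $\cE[S,\theta,d]$,
\[\|w-\bar w\|_2\le\min\big(2\sigma,\,8\|x-\bar x\|_2^{1/3}\big).\]
\end{enumerate}
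\end{lem}

\begin{proof}
Let $I\subseteq\T$ be the arc of length $\sigma$ centered at $1/2$. Let $q\colon\T\to\R$ be the continuous odd function with derivative $q'=\sigma^{-1}1_I-1$. It is $\sigma^{-1}$-Lipschitz. The map $t\mapsto t+q(t)$ of $\T$ sends the complement of $I$ to $0$ and stretches $I$ affinely once around the circle. Put $\zeta=F^{-1}E\in\cA$, so that $\|\zeta\|\le\sigma/4$. We will solve the equation
\begin{equation}\label{E:stair}
w=y+\zeta q(y)\pmod1
\end{equation}
by first describing the law of its solution $y$.

Condition on $\cE$. For finite $K\subseteq A$, write $\zeta_K=\zeta|_{K\times K}$. The map $\Phi_K(y)=y+\zeta_Kq(y)$ of $\T^K$ lifts to the identity plus a periodic strict contraction. So it is a piecewise affine homeomorphism, and its Jacobian
\[J_K(y)=\det\big(1+\zeta_K\diag(q'(y_v))_{v\in K}\big)\]
is a positive probability density. The determinant is affine in each $q'(y_v)$, and $\int q'=0$. Integrating out $y_v$ therefore turns $J_K$ into $J_{K\setminus\{v\}}$. Let $y\in\T^A$ have these marginals, and let $S=\{v:y_v\in I\}$.

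The densities depend only on $S$. So given $\cE[S]$ the $y_v$ are independent, each uniform on $I$ or on its complement. Both arcs are symmetric and $q$ is odd. Hence the $q(y_v)$ are conditionally orthogonal, and $q(y)$ is tempered.

Define $w$ by \eqref{E:stair}. Each $\Phi_K(y|_K)$ is Haar distributed on $\T^K$, and these converge to $w$ coordinatewise in probability as $K$ increases to $A$. So $w$ is Haar distributed given $\cE$. If $y,\bar y$ are conditionally independent copies over $\cE[w]$, then Lemma \ref{L:tempered} gives
\[\|y-\bar y\|_2\le\|\zeta\|\,\|q(y)-q(\bar y)\|_2\le\tfrac14\|y-\bar y\|_2.\]
Thus $y$ is $\cE[w]$-measurable, and we may regard it as a function of the field $w$ in the statement.

(i): For $K\subseteq V$ and $t\in\Z^K$, let $\Delta$ be the diagonal matrix with entries $\sigma^{-1}1_{t_u\ge1}-1$ for $u\in K\cap A$, and $0$ elsewhere. Put
\[\Gamma=(1+\zeta\Delta)^{-1}\zeta,\qquad\text{so that }\|\Gamma\|\le\sigma/3.\]
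For $v\in A\setminus K$, let $\pi_v(K,t)$ be the measure on $\{0,1\}$ with mean $\sigma+(1-\sigma)\Gamma_{vv}$. For $v\notin A$ let it be $\delta_0$.

If $K\subseteq A$ is finite and $t=1_S|_K$, then the Schur complement formula gives $J_{K\cup\{v\}}/J_K=1+q'(y_v)\Gamma_{vv}$. Integrating over $y_v\in I$ proves (a) for finite $K$. The general case follows from martingale convergence and strong convergence of the Neumann series. Taking $K=\emptyset$ gives $\PP(o\in S)\le2\sigma$.

For two fields $t,t'$ on $K$ we have $\Gamma-\Gamma'=\Gamma(\Delta'-\Delta)\Gamma'$. By mass transport and Cauchy--Schwarz,
\[\E|\Gamma_{oo}-\Gamma'_{oo}|\le\E\Big[|\Delta_{oo}-\Delta'_{oo}|\sum_v|\Gamma_{vo}||\Gamma'_{ov}|\Big]\le\frac\sigma9\|t-t'\|_1.\]
This proves (b).

(ii): Let $u=y+q(y)\in\T^A$, which vanishes off $S$. Applying $F$ to \eqref{E:stair} gives $\theta=Ny+Eu$. For $v\in S$ we have $\ell(y_v)=(1-\sigma)/2+\sigma\ell(u_v)$, and so $Ny_v=Mu_v$ because $N-M$ is even. Thus
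\[\theta|_S=B(u|_S),\qquad\theta_v=Ny_v+(Eu)_v\quad(v\in A\setminus S).\]
For $v\in A\setminus S$, the number $N\{y_v\}$ is uniform on an interval of length $N-M$ with integer endpoints. So $d_v=\lfloor N\{y_v\}\rfloor$ and $Ny_v\in\T$ are independent and uniform. It follows that $d$, $\theta|_{A\setminus S}$ and $u|_S$ are independent and uniform given $\cE[S]$. Put $x=u|_S-\iota_B(\theta|_S)$ and apply Lemma \ref{L:section} over $\cE[S]$.

(iii): By \eqref{E:stair} and Lemma \ref{L:tempered} we have $\|w-\bar w\|_2\le2\|y-\bar y\|_2$. Since the two copies have the same $S$ and $d$, we have $|y_v-\bar y_v|\le\sigma$ everywhere. This is the first bound.

Let $\delta=\|x-\bar x\|_2=\|u-\bar u\|_2$. On $S$ we have $|y_v-\bar y_v|\le|\ell(u_v)-\ell(\bar u_v)|$. Off $S$ we have $\{y_v\}=(d_v+\ell((\theta-Eu)_v))/N$. So \eqref{E:schur} and \eqref{E:cut} give
\[\|y-\bar y\|_2\le2\delta^{1/3}+\frac2N(N^2\delta)^{1/3}\le4\delta^{1/3}.\qedhere\]
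\end{proof}

It is important that the constant $8$ in (iii) does not depend on $N$ or on the support of $E$.

We next bring $B$ much closer to a scalar. Call a kernel $T$ \emph{triangular} if its index set has an $\cE$-measurable coloring by a finite ordered set such that, for $u\ne v$, we have $T_{uv}=0$ unless $v$ has a smaller color than $u$. In the rest of the paper $\varepsilon_*$ is a sufficiently small absolute constant.

\begin{lem}\label{L:precondition}
Suppose that $G$ acts freely on the factor corresponding to $\cE$. Let $0<\varepsilon\le\varepsilon_*$, let $2\le M\le\exp(\varepsilon^{-1/8})$ be an integer, and let $B$ be an integer kernel on $S$ with $\|B-M\|\le\varepsilon^{1/2}M$. Then there are triangular integer kernels $h',h''$ on $S$, with diagonal entries in $[1,2M^{40}]$, such that
\[\|h'h''B-M^{81}\|\le\varepsilon^{10}M^{81}.\]
\end{lem}

\begin{proof}
Write $B=M(1+R)$, and join $u$ to $v$ if $R_{uv}$ or $R_{vu}$ is nonzero. Since $MR$ is integral, this graph has degree at most $2\varepsilon M^2$. So its balls of radius $40$ have at most $M^{80}$ points. A Borel graph of degree at most $D$ has a Borel proper coloring with $D+1$ colors \cite{KST}. By freeness, we can therefore color $S$ with colors $0,\dots,2^k-1$ so that distinct points at distance at most $40$ get different colors, where $k+1\le200\log M$.

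Let $\Pi T$ be the matrix which keeps the entries $T_{uv}$ for which $v$ has a smaller color than $u$, and let $\Pi'=\operatorname{id}-\Pi$. Sort these entries by the first binary digit at which the two colors differ. This writes $\Pi T$ as a sum of $k$ operators, each an orthogonal direct sum of corners of $T$. So $\|\Pi\|,\|\Pi'\|\le k+1$. Moreover,
\[\rho=(k+1)\|R\|\le200\varepsilon^{3/8}\le\varepsilon^{1/4}.\]
Define $a_0=b_0=1$ and
\[a_{j+1}=-\Pi(a_jR),\qquad b_{j+1}=-\Pi'(Rb_j).\]
Then $\|a_j\|,\|b_j\|\le\rho^j$, so $a=\sum_ja_j$ and $b=\sum_jb_j$ are invertible. They satisfy
\[a(1+R)=1+\Pi'(aR),\qquad(1+R)b=1+\Pi(Rb).\]
The ranges of $\Pi$ and $\Pi'$ are algebras. By the first identity $a(1+R)b-1$ is in the range of $\Pi'$, and by the second it is in the range of $\Pi$. So it is zero, and $ba=(1+R)^{-1}$.

Put $h'=M^{40}\sum_{j\le40}b_j$ and $h''=M^{40}\sum_{j\le40}a_j$. These are integer kernels. Their entries only join points at distance at most $40$, so both are triangular, for opposite orders of the colors. The two truncated sums are within $2\rho$ of $1$, which gives the bound on the diagonals. They are within $2\rho^{41}$ of $b$ and $a$, so
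\[\|M^{-81}h'h''B-1\|\le16\rho^{41}\le\varepsilon^{10}.\qedhere\]
\end{proof}

Call a pair $(\varepsilon,N)$ \emph{admissible} if $0<\varepsilon\le\varepsilon_*$ and $N$ is an integer with $\varepsilon^{-1}\le N\le\exp(\varepsilon^{-1/8})$.

\begin{prop}\label{P:scalar}
Let $G$ be nonamenable, let $(\varepsilon,N)$ be admissible, and let $F\in M_n(\Z(G))$ satisfy $\|F-N\|\le\varepsilon N$. Then $X_F\times\bB\cong\bB'$ for Bernoulli shifts $\bB,\bB'$ of finite base entropy. The base entropy of $\bB$ can be taken to be at most $Cn\varepsilon^{1/4}$, where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Put $\varepsilon_j=\varepsilon^{10^j}$ and $N_0=N$. Given $N_j$, choose an integer $M_j$ of the same parity such that
\[\varepsilon_j^{1/2}\le\sigma_j:=M_j/N_j\le2\varepsilon_j^{1/2},\]
and put $N_{j+1}=M_j^{81}$. Then $N_{j+1}\ge\varepsilon_j^{-40}$ and $\log N_{j+1}\le81\varepsilon_j^{-1/8}$, so every pair $(\varepsilon_j,N_j)$ is admissible.

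Let $\chi,\theta_0,\tau_0,\theta_1,\tau_1,\dots$ be independent i.i.d.\ uniform fields, with the $\theta_j$ taking values in $\T$ and the others in $[0,1]$. Together they form a Bernoulli shift $\Omega$, and we use the same letter for its $\sigma$-algebra. Let $x_0\in X_F$ be Haar distributed and independent of $\Omega$.

We construct increasing $\sigma$-algebras $\cE_j$, sets $A_j$ and integer kernels $F_j$ on $A_j$ which are $\cE_j$-measurable, and fields $w_j\in\T^{A_j}$. They will satisfy
\[\|F_j-N_j\|\le\varepsilon_jN_j,\qquad F_jw_j=\theta_j|_{A_j},\]
as well as the following condition:
\begin{itemize}
\item[$(*)$] given $\cE_j$, the fields $w_j$, $\theta_j|_{V\setminus A_j}$, $\tau_j$, $\theta_{j+1}$, $\tau_{j+1},\dots$ are independent and have i.i.d.\ uniform coordinates.
\end{itemize}
To start, let $\cE_0$ be generated by $\chi$, and put $A_0=V$, $F_0=F$ and $w_0=x_0+\iota_F(\theta_0)$.

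Given stage $j$, apply Lemma \ref{L:split} to $F_j$ and $w_j$, with $M=M_j$. Call the resulting objects $A_{j+1}$, $d_j$, $x_{j+1}$ and $B_j$. Next apply Lemma \ref{L:picard} to $1_{A_{j+1}}$ over $\cE_j$, using $\tau_j$ and a fresh field $\upsilon_j$, to get a family $\cT_j$. Put
\[\cE_{j+1}=\cE_j[\theta_j,\tau_j,\cT_j,d_j].\]
Then $A_{j+1}$ and $B_j$ are $\cE_{j+1}$-measurable. The family $\cT_j$ is measurable with respect to $\cE_j[A_{j+1},\tau_j,\upsilon_j]$. So by Lemma \ref{L:split} (ii), $x_{j+1}$ is Haar distributed on $X_{B_j}$ given $\cE_{j+1}$.

Let $h',h''$ be given by Lemma \ref{L:precondition} for $B_j$ over $\cE_{j+1}$, and put $F_{j+1}=h'h''B_j$. For $v\in A_{j+1}$ choose fresh, independent, uniform integers $k'_v\in[0,h'_{vv})$ and $k''_v\in[0,h''_{vv})$. Write $k_j$ for the pair of fields $(k',k'')$. Define $z\in\T^{A_{j+1}}$, one color at a time, by
\[z_v=\frac1{h'_{vv}}\Big(\ell\Big(\theta_{j+1,v}-\sum_{u\ne v}h'_{vu}z_u\Big)+k'_v\Big)\bmod1.\]
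Then $h'z=\theta_{j+1}|_{A_{j+1}}$. By induction on the color, $z$ is Haar distributed given $\cE_{j+1}[x_{j+1}]$. In the same way, use $k''$ to get a Haar distributed field $c_j$ with $h''c_j=z$. Finally put
\[w_{j+1}=x_{j+1}+\iota_{B_j}(c_j).\]
By Lemma \ref{L:section} we have $B_jw_{j+1}=c_j$, and the inductive requirements hold.

Consider the $\sigma$-algebras
\[\cL=\Omega[x_0,\cT_0,k_0,\cT_1,k_1,\dots],\qquad\cR=\Omega[\cT_0,d_0,\cT_1,d_1,\dots]=\bigvee_j\cE_j.\]
The construction shows that all $w_j$ and $d_j$ are $\cL$-measurable, so $\cR\subseteq\cL$. We need three facts.

\emph{Claim 1: $(\cT_0,k_0,\cT_1,k_1,\dots)$ is a tower over $\Omega[x_0]$ of cost $O(\varepsilon^{1/4})$.}

\emph{Claim 2: $(\cT_0,d_0,\cT_1,d_1,\dots)$ is a tower over $\Omega$ of finite cost.}

\emph{Claim 3: $\cL=\cR$.}

Given these, Lemma \ref{L:tower} provides an isomorphism $\Omega\times X_F\times\bB\cong\Omega\times\bB'$ over $\Omega$. Lemma \ref{L:omega} then replaces $\Omega$ by a Bernoulli shift of arbitrarily small entropy, and the proposition follows.

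For Claim 1, the tower property holds for $\cT_j$ by Lemma \ref{L:picard} (ii), and for $k_j$ by construction. Since $\PP(o\in A_{j+1})\le2\sigma_j$, the cost of $\cT_j$ is $O(\varepsilon_j^{1/4})$. The cost of $k_j$ is at most $4\sigma_j\log(2M_j^{40})=O(\varepsilon_j^{3/8})$.

For Claim 2, the $\sigma$-algebra preceding $\cT_j$ is generated by $\cE_j[\tau_j]$ and the fields $\theta_j,\theta_{j+1},\tau_{j+1},\dots$. By $(*)$ and Lemma \ref{L:split} (ii), these last fields are independent of $(A_{j+1},\upsilon_j)$ given $\cE_j[\tau_j]$. So conditioning on them does not change the law of $\cT_j$, and Lemma \ref{L:picard} (i) applies. For the same reason $d_j$ has independent coordinates given $\Omega$, $\cE_j$ and $\cT_j$. The cost of $d_0$ is at most $\log N$, and that of $d_{j+1}$ is at most $2\sigma_j\log N_{j+1}=O(\varepsilon_j^{3/8})$.

For Claim 3, take two conditionally independent copies of the whole construction over $\cR$, and put $p_j=\|w_j-\bar w_j\|_2$. We have
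\[x_{j+1}=w_{j+1}-B_j^{-1}\{B_jw_{j+1}\}\pmod1.\]
The field $\{B_jw_{j+1}\}=\{c_j\}$ is tempered over $\cE_{j+1}$. Also $\|B_j\|\le2M_j$ and $\|B_j^{-1}\|\le2/M_j$. So Lemma \ref{L:tempered}, \eqref{E:schur} and \eqref{E:cut} give
\[\|x_{j+1}-\bar x_{j+1}\|_2\le p_{j+1}+\frac4{M_j}\big(4M_j^2p_{j+1}\big)^{1/3}\le8p_{j+1}^{1/3}.\]
By Lemma \ref{L:split} (iii),
\[p_j\le16p_{j+1}^{1/9}\qquad\text{and}\qquad p_j\le4\varepsilon^{10^j/2}.\]
Hence for every $m>j$,
\[p_j\le16^{9/8}\big(4\varepsilon^{10^m/2}\big)^{9^{j-m}}.\]
The right hand side tends to $0$ as $m\to\infty$. So every $w_j$ is $\cR$-measurable. Then so are $x_0=w_0-\iota_F(\theta_0)$ and $c_j=B_jw_{j+1}$. Finally, $k_j$ is determined by $c_j$, $\theta_{j+1}$ and $\cE_{j+1}$. This proves Claim 3.
\end{proof}

\section{Stable isomorphism}\label{S:stable}

Until the final proof, $G$ is nonamenable. Stable isomorphism classes of actions form a commutative monoid under products. We write it additively, so that $0$ is the class of stably Bernoulli actions. If $f\in M_n(\Q(G))$ and $\lambda(f)$ is invertible, let $\kappa(f)$ be the class of $X_{Nf}$, where $N$ is any positive integer clearing the denominators. This is well defined by \eqref{E:scale}.

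\begin{prop}\label{P:homotopy}
The map $\kappa$ extends to a locally constant homomorphism on each $GL_n(\Cr)$, and induces a homomorphism on $KO_1(\Cr)$.
\end{prop}

\begin{proof}
Let $f,g$ be integral, with $\lambda(f),\lambda(g)$ invertible. By Lemma \ref{L:section}, the maps
\[(x,x',\theta)\mapsto x+\iota_f(x'+\iota_g(\theta)),\qquad(x'',\theta)\mapsto x''+\iota_{gf}(\theta)\]
are isomorphisms from $X_f\times X_g\times\T^V$ and from $X_{gf}\times\T^V$ onto $\T^V$. In both cases $\theta$ is recovered by applying $gf$. So Lemma \ref{L:omega} gives $\kappa(gf)=\kappa(g)+\kappa(f)$. The same identity follows for rational $f,g$.

We next show that $\kappa(1-R)=0$ if $R$ is rational and $\|R\|\le1/2$. Let $q$ be a common denominator for $R$. For a large integer $m$, put $l=\lceil\log_2m\rceil$ and
\[f_j=1-\frac jmR,\qquad g_j=\sum_{i<l}\Big(\frac jmR\Big)^i\qquad(0\le j\le m).\]
For $j<m$, both $g_jf_j$ and $g_jf_{j+1}$ are within $2/m$ of $1$, and both become integral after multiplication by $N=(qm)^l$. Since $\log N=O((\log m)^2)$, the pair $(2/m,N)$ is admissible for large $m$. By Proposition \ref{P:scalar}, both $\kappa(f_j)$ and $\kappa(f_{j+1})$ are inverses of $\kappa(g_j)$. Inverses in a monoid are unique, so $\kappa(f_m)=\kappa(f_0)=0$.

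Now let $a\in GL_n(\Cr)$, and choose a rational $g$ with $\|ga-1\|<1/2$. For every rational $f$ near $a$ we have $\kappa(g)+\kappa(f)=0$. So $\kappa(f)$ is the same for all such $f$, and we call this value $\kappa(a)$. The extension is locally constant and multiplicative, and $\kappa(a\oplus1)=\kappa(a)$.
\end{proof}

To deal with nontrivial classes we use the following observation. A Gaussian lift of Haar measure on $X_f$ depends on $f$ essentially only through $ff^*$. So it is close to a product measure when $f$ is close to a multiple of an orthogonal matrix.

\begin{prop}\label{P:orthogonal}
If $O\in M_n(\ell^1(G,\R))$ satisfies $O^*O=OO^*=1$, then $\kappa(O)=0$.
\end{prop}

\begin{proof}
Let $\|T\|_{\ell^1}$ be the largest $\ell^1$-norm of a row or column of $T$. In this proof $|T|$ is the matrix of absolute values of the entries of $T$. Let $\eta>0$ be a small absolute constant. Choose a rational $g$ so close to $O$ in $\ell^1$ that $\kappa(g)=\kappa(O)$ and $g$ has an $\ell^1$ inverse $\xi$ with $\|\xi^*\xi-1\|_{\ell^1}\le\eta$. Choose $N\ge3$ so that $F=Ng$ is integral. For $r\ge1$ define
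\[\phi(z)=\frac{e^{-\pi z^2/r^2}}{\sum_{k\in\Z}e^{-\pi(z+k)^2/r^2}},\qquad\psi=-\log\phi.\]
By Poisson summation, $\psi''=2\pi r^{-2}(1+\beta)$ with $\|\beta\|_\infty\to0$ as $r\to\infty$. Fix $r$ with $\|\beta\|_\infty\|\xi\|_{\ell^1}^2\le\eta$.

Let $x\in X_F$ be Haar distributed. Given $x$, choose $z_v\in x_v+\Z$ independently, with probabilities $\phi(z_v)$. Then $s=Fz$ is an integrable integer field. Since $z=\xi s/N$, the field $s$ determines $z$ and $x$. We show that $s$ is weakly dependent over the trivial $\sigma$-algebra.

Consider the formal sum $H(t)=\sum_v\psi((\xi t)_v/N)$. Put
\[a=\frac{2\pi}{(rN)^2}\le1,\qquad J=|\xi^*\xi-1|+\|\beta\|_\infty|\xi^*||\xi|.\]
Then $\|J\|_{\ell^1}\le2\eta$ and
\begin{equation}\label{E:hessian}
|\partial_u\partial_vH-a\delta_{uv}|\le aJ_{uv}.
\end{equation}
Let $C_0$ be the absolute constant in Claim 2 below, and take $\eta\le1/4$ with $2C_0\eta\le1/3$. Then $D=\sum_{j\ge1}(C_0J)^j$ satisfies $\|D\|_{\ell^1}\le1/2$.

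Call $t\in\R^V$ \emph{moderate} if $(1+D)^2|\xi^*||\xi||t|$ is finite at every site. An integrable field is almost surely moderate. Since $|\psi'(z)|=O(|z|)$, the change in $H$ under a finite modification of a moderate $t$ is an absolutely convergent sum. For finite $\Lambda\subseteq V$, let $\gamma_\Lambda(t)$ be the probability measure proportional to $e^{-H}$ on the configurations which are integral on $\Lambda$ and agree with $t$ elsewhere. It exists because $H$ is uniformly convex. Let $\gamma_{\Lambda,v}(t)$ be its marginal at $v$, and write $\gamma_v=\gamma_{\{v\},v}$.

\emph{Claim 1: the conditional law of $s$ given $s|_{V\setminus\Lambda}$ is $\gamma_\Lambda(s)$.}

Let $k\in\Z^V$ be finitely supported and put $b=F^{-1}k\in\ell^1(V)$. Then $x+b$ is Haar distributed on $X_F$. Given $x+b$, the coordinates of $z+b$ are independent with weights $\phi(\cdot-b_v)$. These differ from the weights $\phi$ by $O(|b_v|)$ in total variation. By Kakutani's theorem on product measures, the law of $s+k$ has density
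\[\prod_v\frac{\phi(z_v-b_v)}{\phi(z_v)}=e^{H(s)-H(s-k)}\]
with respect to the law of $s$. Letting $k$ range over $\Z^\Lambda$ proves the claim.

\emph{Claim 2: $W(\gamma_v(t),\gamma_v(t'))\le C_0\sum_{u\ne v}J_{vu}|t_u-t'_u|$ for moderate $t,t'$.}

As a function of the $v$-coordinate $k$, the energy has second derivative in $[a/2,2a]$. If $k_0$ is its real minimizer, then it exceeds its minimum by an amount between $a(k-k_0)^2/4$ and $a(k-k_0)^2$. Since $a\le1$, comparison with Gaussian sums shows that $\gamma_v(t)$ has variance at most $C_0/a$, for an absolute constant $C_0$.

Now move along the segment from $t$ to $t'$. By \eqref{E:hessian}, the derivative of the energy along the segment is a Lipschitz function of $k$, with constant $a\sum_{u\ne v}J_{vu}|t_u-t'_u|$. The derivative of the mean of a $1$-Lipschitz function is minus its covariance with this function. The claim follows from the variance bound.

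\emph{Claim 3: $W(\gamma_{\Lambda,v}(t),\gamma_{\Lambda,v}(t'))\le\sum_{u\notin\Lambda}D_{vu}|t_u-t'_u|$ for $v\in\Lambda$.}

Start with any coupling of $\gamma_\Lambda(t)$ and $\gamma_\Lambda(t')$. Repeatedly pick a uniform site of $\Lambda$ and resample it in both copies, using the quantile coupling. This preserves both marginals. Let $\delta_u$ be the upper limit of the expected absolute difference at $u$. Then $\delta_u=|t_u-t'_u|$ off $\Lambda$, and $\delta\le C_0J\delta$ on $\Lambda$ by Claim 2. Iterating this inequality proves the claim.

Let $t\in\Z^K$ be moderate when extended by zero, and let $v\notin K$. We define
\[\pi_v(K,t)=\lim_{\Lambda\uparrow V\setminus K}\gamma_{\Lambda,v}(t),\]
and we put $\pi_v(K,t)=\delta_0$ if $t$ is not moderate. To see that the limit exists, let $m_u$ be the absolute first moment of the $u$-coordinate under some $\gamma_{\Lambda'}(t)$. Claim 2 with $t'=0$ gives $m\le c+|t|+C_0Jm$ for a constant $c$ independent of $\Lambda'$. Hence $m\le m^*:=(1+D)(c+|t|)$. For $v\in\Lambda\subseteq\Lambda'\subseteq V\setminus K$, condition on the coordinates outside $\Lambda$ and apply Claim 3 to get
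\[W(\gamma_{\Lambda,v}(t),\gamma_{\Lambda',v}(t))\le\sum_{u\notin\Lambda\cup K}D_{vu}m^*_u.\]
This tends to zero as $\Lambda$ increases.

In the same way, Claims 1 and 3 bound the expected distance between $\gamma_{\Lambda,v}(s1_K)$ and the law of $s_v$ given $s|_K$ by $\sum_{u\notin\Lambda\cup K}D_{vu}\E|s_u|$. This proves (a). Claim 3 passes to the limit, and since $\|D\|_{\ell^1}\le1/2$ it gives (b) by mass transport.

Let $\cT$ be given by Lemma \ref{L:picard}. Then $\cT$ is a tower over the Bernoulli shift $\tau$, and $(z-\{x\},\cT)$ is a tower over $(\tau,x)$. Both have finite cost, and together with their bases they generate the same $\sigma$-algebra. By Lemmas \ref{L:tower} and \ref{L:omega}, $X_F$ is stably Bernoulli.
\end{proof}

\begin{lem}\label{L:assembly}
Every class in the image of the assembly map $KO_1^G(\underline{E}G)\to KO_1(\Cr)$ contains an orthogonal element of $M_m(\ell^1(G,\R))$ for some $m$.
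\end{lem}

\begin{proof}
We recall the definition of the assembly map \cite{BCH,BK}. An element of its domain is represented by a proper cocompact locally compact $G$-space $Z$, a real Hilbert space $\cH$ with an orthogonal representation $U$ of $G$ and a covariant nondegenerate representation of $C_0(Z,\R)$, and a bounded skew-adjoint operator $D$. The operators $\varphi(D^2+1)$ and $[D,\varphi]$ are compact for all $\varphi\in C_0(Z,\R)$. After the usual averaging, $D$ commutes with $U$ and is properly supported.

Choose $c\in C_c(Z)$ with $c\ge0$ and $\sum_g(gc)^2=1$. For a $G$-invariant, properly supported operator $T$ put
\[\widetilde T=\sum_gg\otimes cTU_gc\in\R(G)\otimes B(\cH).\]
The sum is finite. The map $T\mapsto\widetilde T$ is a $*$-homomorphism, since it is conjugation by the isometry $\zeta\mapsto(cU_g^{-1}\zeta)_g$ of $\cH$ into $\ell^2(G,\cH)$. So $p=\widetilde1$ is a projection, and $\widetilde D^2+p$ has compact coefficients.

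The assembly map gives the index of the skew-adjoint Fredholm operator $\widetilde D$ on the Hilbert module $p(\Cr\otimes\cH)$. By the exponential formula for the index in this degree \cite{AS,BL}, this class is represented, up to a choice of sign convention, by the orthogonal element
\[O=1-p-p\exp(\pi\widetilde D).\]
We have $1+e^{\pi z}=(1+z^2)h(z)$ for an entire function $h$ with real coefficients. So
\[O-1=-(\widetilde D^2+p)h(\widetilde D)\]
lies in the ideal $\ell^1(G,K(\cH))$ of the Banach algebra $\ell^1(G,B(\cH))$.

If $P$ is a large finite rank projection on $\cH$, then $O_1=1+P(O-1)P$ is close to $O$ in $\ell^1$. The element $O_1(O_1^*O_1)^{-1/2}$, defined by the binomial series, is orthogonal and has the same class as $O$. It is the direct sum of the identity and a matrix over $\ell^1(G,\R)$ whose size is the rank of $P$. Replacing it by its adjoint changes the sign of the class, so the convention does not matter.
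\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:K} and Corollary \ref{C:all}]
Suppose first that $G$ is amenable. For $N\ge2$, the action $X_{Nf}$ is free by \eqref{E:scale} and is a factor of a Bernoulli shift by Lemma \ref{L:section}. It is therefore Bernoulli by Ornstein--Weiss \cite{OW}, and its entropy is finite by \cite{HayesFK}. All the statements follow in this case.

Now let $G$ be nonamenable. By Proposition \ref{P:homotopy}, the stable isomorphism class of $X_f$ depends only on $[f]$. By Proposition \ref{P:orthogonal} and Lemma \ref{L:assembly}, it is trivial if $[f]$ is in the image of the assembly map.

In that case choose a Bernoulli shift $\bB$ of finite base entropy $b$ such that $X_f\times\bB$ is Bernoulli. Over any countably infinite group, Bernoulli shifts with equal base entropy are isomorphic \cite{Seward}. So if $n\log N\ge b$, then $(\Z/N\Z)^V$ is the product of $\bB$ and another Bernoulli shift. By \eqref{E:scale}, $X_{Nf}$ is Bernoulli. This proves Theorem \ref{T:K}.

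If the complex assembly map for $G$ is an isomorphism, then so is the real one \cite{BK}. This gives Theorem \ref{T:main}.

For Corollary \ref{C:all} (i), the segment from $f$ to $1$ consists of invertible elements, so $[f]=0$. Applying this to $f^*f$ gives $\kappa(f^*)+\kappa(f)=0$, which is (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C.~Akemann and P.~Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. \textbf{98} (1976).

\bibitem{AS} M.~Atiyah and I.~Singer, \emph{Index theory for skew-adjoint Fredholm operators}, Publ. Math. IH\'ES \textbf{37} (1969).

\bibitem{Atk} F.~Atkinson, \emph{Some aspects of Baxter's functional equation}, J. Math. Anal. Appl. \textbf{7} (1963).

\bibitem{Austin} T.~Austin, \emph{Measure concentration and the weak Pinsker property}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem{BCH} P.~Baum, A.~Connes and N.~Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. \textbf{167} (1994).

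\bibitem{BK} P.~Baum and M.~Karoubi, \emph{On the Baum--Connes conjecture in the real case}, Q. J. Math. \textbf{55} (2004).

\bibitem{BL} J.~Boersema and T.~Loring, \emph{$K$-theory for real $C^*$-algebras via unitary elements with symmetries}, New York J. Math. \textbf{22} (2016).

\bibitem{BowenOrn} L.~Bowen, \emph{Every countably infinite group is almost Ornstein}, Contemp. Math. \textbf{567} (2012).

\bibitem{BowenFRI} L.~Bowen, \emph{Finitary random interlacements and the Gaboriau--Lyons problem}, Geom. Funct. Anal. \textbf{29} (2019).

\bibitem{Dob} R.~Dobrushin, \emph{Prescribing a system of random variables by conditional distributions}, Theory Probab. Appl. \textbf{15} (1970).

\bibitem{DM} J.~Doolittle and A.~McDonough, \emph{Fragmenting any parallelepiped into a signed tiling}, arXiv:2307.07900.

\bibitem{HayesFK} B.~Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. \textbf{26} (2016).

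\bibitem{HayesWE} B.~Hayes, \emph{Weak equivalence to Bernoulli shifts for some algebraic actions}, arXiv:1709.05372.

\bibitem{HayesHM} B.~Hayes, \emph{Harmonic models and Bernoullicity}, arXiv:1904.03528.

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001).

\bibitem{Kechris} A.~Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr. \textbf{160}, Amer. Math. Soc., 2010.

\bibitem{KST} A.~Kechris, S.~Solecki and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999).

\bibitem{Laf} V.~Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. \textbf{149} (2002).

\bibitem{LiLiu} H.~Li and K.~Liu, \emph{Bernoullicity of lopsided principal algebraic actions}, arXiv:2108.09907.

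\bibitem{LS} D.~Lind and K.~Schmidt, \emph{New examples of Bernoulli algebraic actions}, arXiv:1905.09966.

\bibitem{McD} A.~McDonough, \emph{A family of matrix-tree multijections}, arXiv:2007.09501.

\bibitem{MY} I.~Mineyev and G.~Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. \textbf{149} (2002).

\bibitem{OAI} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, 2026.

\bibitem{OW} D.~Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987).

\bibitem{Popa} S.~Popa, \emph{Some computations of $1$-cohomology groups and construction of non-orbit-equivalent actions}, J. Inst. Math. Jussieu \textbf{5} (2006).

\bibitem{RS} D.~Rudolph and K.~Schmidt, \emph{Almost block independence and Bernoullicity of $\Z^d$-actions by automorphisms of compact abelian groups}, Invent. Math. \textbf{120} (1995).

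\bibitem{Seward} B.~Seward, \emph{Bernoulli shifts with bases of equal entropy are isomorphic}, J. Mod. Dyn. \textbf{18} (2022).

\bibitem{Th} J.-P.~Thouvenot, \emph{Quelques propri\'et\'es des syst\`emes dynamiques qui se d\'ecomposent en un produit de deux syst\`emes dont l'un est un sch\'ema de Bernoulli}, and \emph{Remarques sur les syst\`emes dynamiques donn\'es avec plusieurs facteurs}, Israel J. Math. \textbf{21} (1975).

\end{thebibliography}

\end{document}
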